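\documentclass[10pt, a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Pone}{\mathbb{P}^1}
\newcommand{\Fbar}{\overline{F}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\dd}{\mathrm{d}}

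\title{Elliptic curves over function fields\\ with quadratic twists of unbounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every elliptic curve over a global function field of characteristic $2$ or $3$ has quadratic twists of arbitrarily large Mordell--Weil rank. In characteristics $5$ and $7$, we prove that every non-isotrivial elliptic curve has unbounded rank over extensions of degree at most $4032$. The function field analogue of Honda's conjecture therefore fails for all non-isotrivial elliptic curves in characteristic at most $7$. In each odd characteristic $p$, we also give an abelian variety of dimension $(p-1)/2$, without isotrivial factor, whose quadratic twists have unbounded rank. The proofs place many Frobenius twists of the given variety in the Jacobian of one Artin--Schreier curve of bounded gonality.
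\end{abstract}

\section{Introduction}

Let $K$ be a global field and $A$ an abelian variety over $K$. For every finite extension $L/K$, the group $A(L)$ is finitely generated. How quickly can its rank grow with $L$? For number fields, Honda \cite[p.~98]{Honda} conjectured that there is a constant $c(A,K)$ such that
\begin{equation}\label{eq: Honda}
\rk A(L) \leq c(A,K)\,[L:K] \qquad \text{for all finite extensions } L/K.
\end{equation}
If $L/K$ is separable and quadratic, and $A^L$ denotes the corresponding twist, then
\begin{equation}\label{eq: twist}
\rk A(L) = \rk A(K) + \rk A^L(K).
\end{equation}
So \eqref{eq: Honda} would bound the ranks of all quadratic twists of $A$. Both statements are open over number fields. For elliptic curves, boundedness in twist families is supported by the heuristics of \cite{WDEFGR, PPVW} and by the work of Pasten \cite{Pasten}, who derives \eqref{eq: Honda} from a conjecture of Lang in Diophantine approximation.

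From now on, $K$ is a global function field of characteristic $p$. Here one class of exceptions has long been known (see \cite{TS} for odd $p$, and also \cite{Elkies, Ulmer07}).

\begin{theorem}[Tate--Shafarevich]
Let $E_0$ be a supersingular elliptic curve over $\Fp$. The quadratic twists of $E_0$ over $\Fp(t)$ have unbounded rank.
\end{theorem}

Ulmer \cite{Ulmer02} proved that non-isotrivial elliptic curves over $\Fp(t)$ also have unbounded rank, and further examples in Kummer and Artin--Schreier towers appear in \cite{Ulmer07, PriesUlmer}. In these towers the rank is at most linear in the degree, in agreement with \eqref{eq: Honda}. Bouw, Diem and Scholten \cite{BDS, DS} obtained quadratic twists of ordinary constant curves with large rank over $\overline{\mathbb{F}}_p(t)$. In their examples, the curve and its field of definition change as the rank grows. To our knowledge, no non-isotrivial elliptic curve was known to have quadratic twists of unbounded rank, or to violate \eqref{eq: Honda}.

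Our main result settles the question for all elliptic curves in characteristics $2$ and $3$.

\begin{theorem}[= \ref{thm: main}]\label{thm: main intro}
Let $K$ be a global function field of characteristic $2$ or $3$, and let $E$ be any elliptic curve over $K$. The quadratic twists of $E$ have unbounded rank over $K$. More precisely, for every $r \geq 1$ there is $\delta > 0$ such that, for all large $X$, at least $X^{\delta}$ separable quadratic extensions $L/K$ with conductor of norm at most $X$ satisfy $\rk E^L(K) \geq r$.
\end{theorem}

In the next two characteristics, we obtain unbounded rank over extensions of a larger fixed degree.

\begin{theorem}[= \ref{thm: five seven}]\label{thm: five seven intro}
Let $K$ be a global function field of characteristic $p \in \{5,7\}$, and let $E/K$ be a non-isotrivial elliptic curve. Then $\rk E(L)$ is unbounded as $L$ runs over the separable extensions of $K$ of degree at most $d_p$, where $d_5 = 960$ and $d_7 = 4032$.
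\end{theorem}

If the dimension may depend on $p$, the quadratic phenomenon occurs in every characteristic.

\begin{theorem}[= \ref{thm: Jacobians}]\label{thm: Jacobians intro}
Let $K$ be a global function field of odd characteristic $p$, and let $\theta \in K$ be non-constant. The Jacobian of the curve
\[
y^2 = x\bigl(\theta x^{(p-1)/2} - 1\bigr)^2 - 1
\]
has no isotrivial isogeny factor, and its quadratic twists have unbounded rank over $K$.
\end{theorem}

These results are unconditional. They leave open the case of quadratic twists of non-isotrivial elliptic curves for $p \geq 5$, and the validity of \eqref{eq: Honda} for such curves when $p \geq 11$.

We now describe the method. Take a curve $Y$ with a function $s$, both defined over a finite field, and consider the covers $w^p - w = bs$ of $Y$. Suppose that for some non-constant $b \in K$ this cover maps non-trivially to $E$. The covers with parameters $b^p, b^{p^2}, \ldots$ then map to Frobenius twists of $E$, which are isogenous to $E$ over $K$. Any finite number of these covers is dominated by a single curve $P(z) = s$, where $P$ is an additive polynomial. The degree of the function $z$ on this curve is the degree of $s$ on $Y$, however many covers are used. We thus get curves of bounded gonality with many independent morphisms to $E$. This construction is carried out in Section~\ref{sect: families}.

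For $p=2$ and over finite fields, this fibre product is the one used by Gaudry, Hess and Smart \cite{GHS}. Bouw, Diem and Scholten \cite[Theorem 1]{BDS} combined it with the Frobenius isogeny to obtain their examples in characteristic $2$, and theirs is the work closest to ours. They use the $r$ Galois conjugates of a parameter in $\mathbb{F}_{2^r}$, so that the curve and the ground field depend on $r$. A transcendental parameter has an infinite Frobenius orbit inside $K$, which allows us to fix both $E$ and $K$.

In Section~\ref{sect: specialisation} we turn independent morphisms into independent points, using the height argument of Demjanenko and Manin, and we count the quadratic fields that arise. Section~\ref{sect: quadratic} contains the proofs of Theorems~\ref{thm: main intro} and~\ref{thm: Jacobians intro}. For isotrivial curves the Frobenius orbit is finite, and other sources of parameters are needed: the isogeny class in the ordinary case, and the rational points of the curve itself in the supersingular case. Finally, in Section~\ref{sect: five seven}, an explicit identity provides a suitable pair $(Y,s)$ in characteristics $5$ and $7$.

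\section{Artin--Schreier families of curves}\label{sect: families}

In this section $F$ is a perfect field of characteristic $p$, with algebraic closure $\Fbar$. We write $\wp(x) = x^p - x$. Curves over $F$ are smooth, projective and geometrically connected, and we specify them by equations for their function fields.

For a curve $C$ and an abelian variety $A$ over $F$, put
\[
M(C,A) := \Mor_{\Fbar}(C,A)/A(\Fbar).
\]
This group is torsion-free, since a morphism from $C$ with finite image is constant. We call morphisms $C \to A$ \emph{independent} if their classes in $M(C,A)$ are linearly independent over $\Z$.

\subsection{Additive polynomials}

The following lemma is a form of the duality between an additive polynomial and its adjoint, which goes back to Ore \cite{Ore}. The pairing in (iii) is due to Elkies and Poonen (see \cite[\S 4.14]{Goss}). We include the short proof.

\begin{lemma}\label{lem: Ore}
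Let $V \subset \Fbar$ be a finite $\Fp$-subspace which is stable under $\Gal(\Fbar/F)$. There are a separable additive polynomial $P \in F[z]$ of degree $|V|$ and additive polynomials $w_b \in \Fbar[z]$, for $b \in V$, such that:
\begin{enumerate}[(i)]
\item $w_b^p - w_b = bP$ for all $b \in V$;
\item the map $b \mapsto w_b$ is $\Fp$-linear and Galois equivariant;
\item if $G \subset \Fbar$ is the group of roots of $P$, then $(b,c) \mapsto w_b(c)$ is a perfect pairing $V \times G \to \Fp$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n = \dim V$. The polynomial $\prod_{b \in V}(T-b)$ is additive and separable, so it can be written as $\sum_{i=0}^n m_i T^{p^i}$ with $m_i \in F$, $m_0 \neq 0$ and $m_n = 1$. Define
\[
P(z) := \sum_{i=0}^n m_i^{p^{-i}} z^{p^{n-i}}, \qquad c_i(b) := \bigl(m_i b^{p^i}\bigr)^{p^{-n}}, \qquad w_b(z) := \sum_{i=0}^{n-1} \sum_{j=0}^{n-i-1} \bigl(c_i(b)z\bigr)^{p^j}.
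\]
Then $P$ is separable of degree $p^n$, and (ii) is clear. For $b \in V$ we have $\sum_{i=0}^n c_i(b) = 0$ and $c_i(b)^{p^{n-i}} = m_i^{p^{-i}} b$. Hence
\[
w_b^p - w_b = \sum_{i=0}^n \Bigl( \bigl(c_i(b)z\bigr)^{p^{n-i}} - c_i(b)z \Bigr) = bP,
\]
which is (i). It follows that $w_b(c) \in \Fp$ for $c \in G$. If $b \neq 0$, then $w_b$ is non-zero and has degree less than $|G|$, so it does not vanish on all of $G$. As $|G| = |V|$, this proves (iii).
\end{proof}

\subsection{Constructing independent morphisms}

Fix a curve $Y/F$ and a non-constant function $s \in F(Y)$. We call $b \in \Fbar^{\times}$ \emph{admissible} if $bs \notin \wp(\Fbar(Y))$.

\begin{lemma}\label{lem: admissible}
\begin{enumerate}[(i)]
\item If $s$ has a pole of order prime to $p$, then every $b \in \Fbar^\times$ is admissible.
\item If $Y$ and $s$ are defined over a finite field, then every $b \in \Fbar$ which is transcendental over $\Fp$ is admissible.
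\end{enumerate}
\end{lemma}

\begin{proof}
The poles of a function in $\wp(\Fbar(Y))$ have order divisible by $p$, which gives (i). For (ii), expand $s = \sum_j s_j \varpi^{-j}$ at one of its poles, with a uniformiser $\varpi$ and coefficients $s_j$ defined over $\overline{\mathbb{F}}_p$. Choose $j \geq 1$ prime to $p$ such that $s_{jp^i} \neq 0$ for some $i \geq 0$. The additive map
\[
\sum_n g_n \varpi^{-n} \longmapsto \sum_{i \geq 0} (g_{jp^i})^{p^{-i}}
\]
vanishes on $\wp\bigl(\Fbar((\varpi))\bigr)$. So if $b$ is not admissible, then $\sum_i (b s_{jp^i})^{p^{-i}} = 0$. A suitable $p$-power of this relation is a non-trivial polynomial equation for $b$ over $\overline{\mathbb{F}}_p$.
\end{proof}

Let $b$ be admissible and put $\theta = b^{p-1}$. Consider the cover of $Y$ given by
\begin{equation}\label{eq: Ytheta}
Y_\theta : \quad \theta W^p - W = s.
\end{equation}
It is defined over $F(\theta)$. In the coordinate $w = bW$ it becomes $w^p - w = bs$. Thus $Y_\theta$ is a curve, and over $\Fbar$ it is a cyclic cover of $Y$ of degree $p$, with group generated by $\tau : w \mapsto w+1$.

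\begin{definition}
A morphism $\phi$ from $Y_\theta$ to an abelian variety is \emph{new} if $\phi \circ \tau - \phi$ is non-constant.
\end{definition}

This condition does not depend on the choice of the generator $\tau$. It is preserved under Galois conjugation and under composition with an isogeny. It holds if $\phi^*\omega$ is not fixed by $\tau$ for some invariant differential $\omega$, because the pull-back of $\omega$ is additive in the morphism.

\begin{proposition}\label{prop: construction}
Let $A/F$ be an abelian variety, and let $\theta_1, \ldots, \theta_r \in \Fbar^\times$ be pairwise non-conjugate over $F$. Let $V$ be the $\Fp$-span of all $(p-1)$-th roots of all conjugates of the $\theta_i$. Assume that:
\begin{enumerate}[(a)]
\item every non-zero element of $V$ is admissible;
\item for each $i$ there is a new morphism $\phi_i : Y_{\theta_i} \to A$ defined over $F(\theta_i)$.
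\end{enumerate}
Then there are a curve $C/F$, a function $z \in F(C)$ with $\deg z = \deg s$, and $r$ independent morphisms $C \to A$ defined over $F$. If $s$ is separable, so is $z$.
\end{proposition}

\begin{proof}
Let $P$, $w_b$ and $G$ be given by Lemma~\ref{lem: Ore}, and let $z$ be a root of $P(z) = s$. The extension $\Fbar(Y)(z)/\Fbar(Y)$ is Galois, and its group is a subgroup $G' \subset G$ acting by translations on $z$. For non-zero $b \in V$, the element $w_b(z)$ satisfies $\wp(w_b(z)) = bs$. By (a) it does not lie in $\Fbar(Y)$, so $w_b$ does not vanish on $G'$. Since the pairing is perfect, $G' = G$.

The equation $P(z) = s$ therefore defines a curve $C/F$, which is geometrically a $G$-cover of $Y$. Both $F(C)/F(Y)$ and $F(z)/F(s)$ have degree $|V|$, whence $\deg z = \deg s$. The assertion on separability follows from $F(C) = F(Y)F(z)$.

Let $\theta$ be a conjugate of $\theta_i$, and choose $b$ with $b^{p-1} = \theta$. By Lemma~\ref{lem: Ore}(ii), the function $W = w_b(z)/b$ does not depend on this choice. It satisfies \eqref{eq: Ytheta}, so it defines a surjective morphism $\pi_\theta : C \to Y_\theta$. The formation of $\pi_\theta$ commutes with Galois conjugation. An element $c \in G$ acts on $Y_\theta$ through $\tau^{w_b(c)}$. Let $\phi_\theta : Y_\theta \to A$ be the conjugate of $\phi_i$ corresponding to $\theta$, and put
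\[
g_\theta := \phi_\theta \circ \pi_\theta, \qquad f_i := \sum_{\theta \text{ conjugate to } \theta_i} g_\theta.
\]
Each $f_i$ is defined over $F$. It suffices to prove that the $g_\theta$, as $\theta$ runs over all conjugates of all the $\theta_i$, are independent.

Decompose $M(C,A) \otimes \C$ under the action of $G$. The characters of $G$ are the maps $\chi_b(c) = \exp(2\pi \sqrt{-1}\, w_b(c)/p)$ with $b \in V$. If $b^{p-1} = \theta$, then $g_\theta$ is fixed by $\ker \chi_b$, so its only possible non-zero components are along the characters $\chi_{jb}$ with $j \in \Fp$. As $\phi_\theta$ is new, the class of $g_\theta$ is not fixed by $G$. Hence it has a non-zero component along some $\chi_{jb}$ with $j \neq 0$. Distinct values of $\theta$ give distinct lines $\Fp b$, so no other $g_{\theta'}$ has a component along this character. The independence follows.
\end{proof}

\section{From morphisms to rational points}\label{sect: specialisation}

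In the rest of the article, $K$ is a global function field with constant field $k = \Fq$, and $F \subset \Kbar$ is its perfect closure. Let $A$ be an abelian variety over $K$. The map $L \mapsto LF$ is a degree-preserving bijection between finite separable extensions of $K$ and finite extensions of $F$. Moreover,
\begin{equation}\label{eq: inseparable}
\rk A(LF) = \rk A(L).
\end{equation}
Indeed, multiplication by $p^m$ factors through the $p^m$-power Frobenius, so it maps $A(L^{1/p^m})$ into $A(L)$.

\subsection{Specialisation}

The next statement is the argument of Demjanenko and Manin (see \cite[\S 5.2]{Serre}). We write $h$ for the Weil height on $\Pone(\Kbar)$, normalised so that $h(x)$ is the degree of the divisor of poles of $x$ when $x \in K$.

\begin{proposition}\label{prop: specialisation}
Let $C/F$ be a curve, $z \in F(C)$ a function of degree $d \geq 1$, and $f_1, \ldots, f_r : C \to A$ independent morphisms defined over $F$. For all but finitely many $z_0 \in K$, and for every $Q \in C(\Kbar)$ with $z(Q) = z_0$, the points $f_1(Q), \ldots, f_r(Q)$ are linearly independent. In particular, there is a separable extension $L/K$ with $[L:K] \leq d$ and $\rk A(L) \geq r$.
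\end{proposition}

\begin{proof}
Let $\hat h$ be the N\'eron--Tate height attached to a symmetric ample line bundle $\mathcal{L}$ on $A$. For $m \in \Z^r$, put $f_m = \sum_i m_i f_i$. On a curve, the ratio of the heights attached to a line bundle and to an ample line bundle tends to the ratio of their degrees as the second height tends to infinity \cite[Chapter 4, \S 3]{Lang}. By functoriality of heights,
\[
\frac{\hat h(f_m(Q))}{h(z(Q))} \longrightarrow \frac{\deg f_m^*\mathcal{L}}{d} \qquad \text{as } h(z(Q)) \to \infty.
\]
For each $Q$ the left-hand side is a quadratic form in $m$, so the limit is one as well. The limit takes rational values, and it is positive for $m \neq 0$ because $f_m$ is non-constant. It is therefore positive definite. Hence $m \mapsto \hat h(f_m(Q))$ is positive definite as soon as $h(z(Q))$ is large enough, and the $f_i(Q)$ are then independent.

Only finitely many elements of $K$ have height below a given bound, which proves the first assertion. The second follows from \eqref{eq: inseparable}, since $[F(Q):F] \leq d$.
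\end{proof}

\subsection{Counting quadratic extensions}

The norm of an effective divisor $\mathfrak{f}$ of $K$ is $q^{\deg \mathfrak{f}}$.

\begin{proposition}\label{prop: counting}
In the situation of Proposition~\ref{prop: specialisation}, suppose that $z$ is separable of degree $2$. There is $\delta > 0$ such that, for all large $X$, at least $X^\delta$ separable quadratic extensions $L/K$ with conductor of norm at most $X$ satisfy $\rk A(L) \geq r$.
\end{proposition}

\begin{proof}
The curve $C$ has an equation $y^2 = D(z)$ if $p$ is odd, or $y^2 + y = D(z)$ if $p = 2$, with $D \in F(z)$. The map $z$ has a branch point $z_1 \in \Pone(\Kbar)$. Replacing $z$ by $1/z$ if necessary, we may assume that $z_1 \neq \infty$.

If $p$ is odd, then $D_1 := D$ has odd order $e$ at $z_1$. If $p = 2$, there is a polynomial $g$ in $1/(z-z_1)$, with coefficients in $\Kbar$, such that $D_1 := D + g^2 + g$ has odd order $e < 0$ at $z_1$.

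We may replace $K$ by $K' = K^{1/p^m}$ for any $m$. Indeed, $L \mapsto LK'$ preserves ranks by \eqref{eq: inseparable}. It also preserves conductors, since the $p^m$-power map carries $LK'/K'$ isomorphically onto $L/K$. So we may assume that $D \in K(z)$, and that $z_1$ (and $g$, if $p=2$) are defined over a finite Galois extension $K_1/K$.

Let $v$ be a place of $K$ of large degree $n$ which splits completely in $K_1$, and embed $K_1$ in the completion $K_v$. Then $z_1$ is integral at $v$. Fix an auxiliary place $v_0$, independent of $v$, and let $g_K$ be the genus of $K$. By the Riemann--Roch theorem, the functions with pole divisor at most $mv_0$ surject onto $\mathcal{O}_v/\mathfrak{m}_v^2$ whenever $m \deg v_0 \geq 2n + 2g_K - 1$. Hence there is $z_v \in K$ with
\[
v(z_v - z_1) = 1 \qquad \text{and} \qquad h(z_v) \leq 2n + O(1).
\]
Write $D_1 = (z-z_1)^e D_2$. For all but finitely many $v$, the function $D_2$ takes unit values at all points congruent to $z_1$ modulo $v$. For these $v$ we get $v(D_1(z_v)) = e$. The equation $y^2 = D(z_v)$, respectively $y^2+y = D(z_v)$, thus defines a separable quadratic extension $L_v/K$ which is ramified at $v$.

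The conductor of $L_v/K$ has degree at most $2h(D(z_v))$. For odd $p$, this is because it is reduced and supported on the zeros and poles of $D(z_v)$. For $p = 2$, it is supported on the poles, and its exponent at a pole of order $j$ is at most $j+1$. So this degree is at most $cn$, for a constant $c$ independent of $v$.

Each value of $z_v$ arises from finitely many $v$ only, as it determines $L_v$. Proposition~\ref{prop: specialisation} and \eqref{eq: inseparable} then show that $\rk A(L_v) \geq r$ once $n$ is large.

Let $n_0$ be the degree over $k$ of the constant field of $K_1$. By the Chebotarev density theorem \cite[Chapter 9]{Rosen}, for large $n$ divisible by $n_0$ there are $\gg q^n/n$ places of degree $n$ which split completely in $K_1$. A field whose conductor has degree at most $cn$ is ramified at no more than $c$ of them. We therefore obtain $\gg q^n/n$ distinct fields $L_v$, with conductors of norm at most $q^{cn}$. Any $\delta < 1/c$ has the required property.
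\end{proof}

\begin{definition}
We say that $A$ has \emph{many twists of large rank} if, for every $r \geq 1$, there is $\delta > 0$ such that for all large $X$ at least $X^\delta$ separable quadratic extensions $L/K$ with conductor of norm at most $X$ satisfy $\rk A^L(K) \geq r$.
\end{definition}

This property is invariant under $K$-isogeny. It is also invariant under quadratic twist, because multiplying by a fixed quadratic character changes the norms of conductors by a bounded factor.

\begin{corollary}\label{cor: criterion}
Let $Y/F$ be a curve with a separable function $s$ of degree $2$, for which every $b \in \Fbar^\times$ is admissible. Suppose that for infinitely many $\theta \in \Fbar^\times$ there is a new morphism $Y_\theta \to A$ defined over $F(\theta)$. Then $A$ has many twists of large rank.
\end{corollary}

\begin{proof}
These $\theta$ fall into infinitely many conjugacy classes over $F$. Apply Propositions~\ref{prop: construction} and~\ref{prop: counting} with $r + \rk A(K)$ in place of $r$, and use \eqref{eq: twist}.
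\end{proof}

\section{Quadratic twists of large rank}\label{sect: quadratic}

We now produce the morphisms required by Corollary~\ref{cor: criterion}, first for non-isotrivial varieties and then for the two kinds of isotrivial elliptic curves.

\subsection{The curves $B_\theta$ and their Jacobians}\label{sect: Btheta}

Let $(Y,s)$ be the pair defined over $\Fp$ by
\[
y^2 + y = \frac{1}{s} \quad \text{if } p = 2, \qquad\qquad y^2 = s^2 - 1 \quad \text{if } p \text{ is odd}.
\]
In both cases $s$ is separable of degree $2$ and has simple poles. By Lemma~\ref{lem: admissible}(i), every $b \neq 0$ is admissible. For $\theta \neq 0$, define
\[
B_\theta : \quad
\begin{cases}
\eta^2 + \eta = \theta x + 1/x & \text{if } p = 2,\\
\eta^2 = x\bigl(\theta x^{(p-1)/2} - 1\bigr)^2 - 1 & \text{if } p \text{ is odd}.
\end{cases}
\]
These curves are closely related to Kloosterman sums; for odd $p$ they appear in \cite[\S 4]{KS}.

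If $p = 2$, then $B_\theta$ has genus $1$. If $p$ is odd, the right-hand side has degree $p$ and derivative $1 - \theta x^{(p-1)/2}$. It is thus separable, and $B_\theta$ has genus $(p-1)/2$. In both cases there is a unique point above $x = \infty$, which we use to embed $B_\theta$ in its Jacobian $J_\theta$.

\begin{lemma}\label{lem: Btheta}
For every $\theta \in \Fbar^\times$ there is a new morphism $Y_\theta \to J_\theta$ defined over $\Fp(\theta)$. Moreover, $j(J_\theta) = \theta^{-2}$ if $p = 2$, and $j(J_\theta) = \theta^{-1}$ if $p = 3$.
\end{lemma}

\begin{proof}
Let $p = 2$. On $Y_\theta$, the function $w = \theta W$ satisfies $w^2 + w = \theta s$. So $(x,\eta) = (s, y+w)$ defines a non-constant morphism $\phi : Y_\theta \to B_\theta = J_\theta$. We have $\phi \circ \tau = -\phi$, hence $\phi$ is new. In the coordinates $x_1 = \theta x$, $y_1 = \theta x\eta$, the curve $B_\theta$ becomes $y_1^2 + x_1y_1 = x_1^3 + \theta x_1$, whose $j$-invariant is $\theta^{-2}$.

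Let $p$ be odd. The curve $Y_\theta$ is $y^2 = (\theta W^p - W)^2 - 1$, and $(x,\eta) = (W^2, y)$ maps it to $B_\theta$. The regular differential $\dd x/\eta$ pulls back to $2W\,\dd W/y$. This is not fixed by $\tau$, which translates $W$ by a non-zero constant. So the resulting morphism to $J_\theta$ is new. When $p = 3$, the coordinates $x_1 = \theta(\theta x - 1)$, $y_1 = \theta^2\eta$ give the equation $y_1^2 = x_1^3 + \theta x_1^2 - \theta^4$, whose $j$-invariant is $\theta^{-1}$.
\end{proof}

\begin{theorem}\label{thm: Jacobians}
Let $p$ be any prime and let $\theta \in K \setminus k$. Then $J_\theta$ has many twists of large rank, and it has no non-zero isotrivial isogeny factor over $\Kbar$.
\end{theorem}

\begin{proof}
The elements $\theta^{p^i}$, for $i \geq 0$, are distinct and lie in $K$. The abelian variety $J_{\theta^{p^i}}$ is the $p^i$-power Frobenius twist of $J_\theta$, so the iterated Verschiebung is a $K$-isogeny $J_{\theta^{p^i}} \to J_\theta$. Composing it with the morphism of Lemma~\ref{lem: Btheta} gives a new morphism $Y_{\theta^{p^i}} \to J_\theta$ over $K$. The first assertion follows from Corollary~\ref{cor: criterion}.

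For $p = 2$, the second assertion is clear from the $j$-invariant. For odd $p$, put $m = (p-1)/2$ and choose $\lambda$ with $\lambda^m = \theta$. Over a finite extension of $K$, the curve $B_\theta$ is isomorphic to $\eta^2 = x(x^m-1)^2 - \lambda$. At a zero of $\lambda$, this model reduces to a rational curve with $m$ nodes. Thus $J_\theta$ has potentially totally toric reduction there, and so do all its isogeny factors. An isotrivial abelian variety has potentially good reduction everywhere, which concludes the proof.
\end{proof}

\subsection{Ordinary isotrivial curves}

When $\theta$ is constant, we replace its Frobenius orbit by a part of the geometric isogeny class of $J_\theta$. We keep the pair $(Y,s)$ of Section~\ref{sect: Btheta}. Recall that in characteristics $2$ and $3$, an elliptic curve is ordinary if and only if its $j$-invariant is non-zero.

\begin{proposition}\label{prop: ordinary}
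Let $p \in \{2,3\}$ and let $E$ be an ordinary elliptic curve over $k$. Then $E \times_k K$ has many twists of large rank.
\end{proposition}

\begin{proof}
Let $\pi$ be the Frobenius endomorphism of $E$, and put $a = \pi + \bar\pi \neq 0$. The field $\Q(\pi)$ is imaginary quadratic and $p$ splits in it. Neither $2$ nor $3$ splits in $\Q(\sqrt{-1})$ or in $\Q(\sqrt{-3})$, so the only roots of unity in $\Q(\pi)$ are $\pm 1$.

We first show that the geometric isogeny class of $E$ contains infinitely many $j$-invariants of odd degree over $k$. The index of $\Z[\pi^n]$ in $\Z[\pi]$ is $|u_n|$, where $u_n = (\pi^n - \bar\pi^n)/(\pi - \bar\pi)$. The identity
\[
u_n^2 - u_{n+2}u_{n-2} = a^2 q^{n-2}
\]
shows that $u_n$ is unbounded as $n$ runs over odd integers. By \cite[Theorem 4.2]{Waterhouse}, every order containing the Frobenius occurs as an endomorphism ring in an ordinary isogeny class of elliptic curves. So some curve over $\mathbb{F}_{q^n}$ isogenous to $E$ has endomorphism ring $\Z[\pi^n]$. All geometric endomorphisms of an ordinary elliptic curve over a finite field are rational, so orders of different index give different $j$-invariants. This proves the claim.

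By Lemma~\ref{lem: Btheta}, there are thus infinitely many $\theta \in \kbar^{\times}$ of odd degree over $k$ such that $J_\theta$ is isogenous to $E$ over $\kbar$. For such a $\theta$, the space $\Hom_{\kbar}(J_\theta, E) \otimes \Q$ is a line over $\Q(\pi)$. The group $\Gal(\kbar/k(\theta))$ acts on it linearly and through a finite quotient, hence by a character with values in $\{\pm 1\}$.

If this character is trivial, then $J_\theta$ is isogenous to $E$ over $k(\theta)$. Otherwise, since $[k(\theta):k]$ is odd, it is the restriction of the quadratic character of $\Gal(\kbar/k)$. In that case $J_\theta$ is isogenous over $k(\theta)$ to the non-trivial quadratic twist $E'$ of $E/k$. One of the two cases occurs for infinitely many $\theta$. By Lemma~\ref{lem: Btheta} and Corollary~\ref{cor: criterion}, one of $E \times_k K$ and $E' \times_k K$ has many twists of large rank. They are quadratic twists of each other, so both do.
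\end{proof}

\subsection{Supersingular curves}

In characteristics $2$ and $3$, a curve with $j$-invariant $0$ need not be a quadratic twist of a constant curve, so the theorem of Tate and Shafarevich does not cover this case. We use a different pair $(Y,s)$ and obtain the parameters $\theta$ from rational points.

\begin{proposition}\label{prop: supersingular}
Let $p \in \{2,3\}$ and let $E/K$ be an elliptic curve with $j(E) = 0$. Then $E$ has many twists of large rank.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop: specialisation} to the identity morphism of $E$ and a function of degree $2$. Together with \eqref{eq: twist}, it shows that $E$ or one of its quadratic twists has positive rank. We may therefore assume that $E(K)$ is infinite.

Let $p = 3$. Then $E$ has an equation $y^2 = x^3 + a_4x + a_6$ with $a_4 \neq 0$. Rescaling $x$ by $-a_4$ gives
\[
E : \quad \eta^2 = \theta_0 \xi^3 - \xi + a_6, \qquad \theta_0 = -a_4^{-3}.
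\]
Let $(Y,s)$ be given by $y^2 = s+1$. The function $s$ is separable of degree $2$ and has a double pole, so every $b \neq 0$ is admissible. Take a point $(\xi_1,\eta_1) \in E(K)$ with $\eta_1 \neq 0$, and put $\theta = \theta_0\eta_1^4$. The curve $Y_\theta$ is $y^2 = \theta W^3 - W + 1$, and
\[
(W,y) \longmapsto \bigl(\xi_1 + \eta_1^2 W,\ \eta_1 y\bigr)
\]
is an isomorphism $\phi : Y_\theta \to E$ over $K$. Under $\phi$, the map $\tau$ becomes a non-trivial automorphism of $E$ fixing the origin, so $\phi$ is new. Infinitely many $\theta$ arise in this way, and Corollary~\ref{cor: criterion} applies.

Let $p = 2$. Moving an affine rational point to $(0,0)$, we may write
\[
E : \quad y^2 + y = f(s), \qquad f(s) = \alpha s^3 + \beta s^2 + \gamma s, \quad \alpha \neq 0.
\]
We take $Y = E$, with the function $s$. If some $b \neq 0$ were not admissible, Artin--Schreier theory would show that $bs$ or $bs + f(s)$ lies in $\wp(\Fbar(s))$. This is impossible, as both are polynomials of odd degree.

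Given $(s_1,y_1) \in E(K)$, put $\rho = \sqrt{\alpha s_1} \in F$ and $\theta = \rho + \alpha s_1^2$. Expanding $f(s+s_1)$ gives
\[
f(s+s_1) = f(s) + \wp(y_1 + \rho s) + \theta s.
\]
If $\theta \neq 0$, the function $w = \theta W$ on $Y_\theta$ satisfies $\wp(w) = \theta s$. Hence
\[
(s,y,w) \longmapsto \bigl(s + s_1,\ y + w + y_1 + \rho s\bigr)
\]
is a non-constant morphism $\phi : Y_\theta \to E$ over $F$. It is new because $\phi \circ \tau = -\phi$. Finally, $\theta^2 = \alpha s_1 + \alpha^2 s_1^4$ takes infinitely many values, and Corollary~\ref{cor: criterion} applies again.
\end{proof}

\subsection{Conclusion in characteristics $2$ and $3$}

\begin{theorem}\label{thm: main}
Every elliptic curve $E$ over a global function field $K$ of characteristic $2$ or $3$ has many twists of large rank.
\end{theorem}

\begin{proof}
The case $j(E) = 0$ is Proposition~\ref{prop: supersingular}. Suppose that $j(E) \neq 0$, and put $\theta = 1/j(E)$. By Lemma~\ref{lem: Btheta}, the curve $J_\theta$ has the same $j$-invariant as $E$ if $p = 3$, and as the Frobenius twist $E^{(2)}$ if $p = 2$. The only geometric automorphisms of these curves are $\pm 1$. So $J_\theta$ is a quadratic twist of a curve which is $K$-isogenous to $E$, and it suffices to treat $J_\theta$. This is done by Theorem~\ref{thm: Jacobians} if $\theta \notin k$, and by Proposition~\ref{prop: ordinary} if $\theta \in k$.
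\end{proof}

\section{Characteristics $5$ and $7$}\label{sect: five seven}

Throughout this section $p \in \{5,7\}$. The curves $B_\theta$ now have genus greater than one, and we work with the family
\[
H_t : \quad y^2 = 2x^{(p+1)/2} + x + t
\]
instead. For $t$ transcendental over $\Fp$, this is a curve of genus one. We make it an elliptic curve by taking as origin the point at infinity if $p=5$, and the point at infinity where $y/x^2 = 3$ if $p = 7$. The usual formulae for the invariants of a cubic and of a quartic give
\begin{equation}\label{eq: jHt}
j(H_t) = \frac{3}{t^2+1} \quad \text{if } p = 5, \qquad\qquad j(H_t) = -\frac{t^3}{t^3+1} \quad \text{if } p = 7.
\end{equation}
In both cases, $j(H_t)$ is a separable function of $t$ of degree $(p-1)/2$.

\subsection{An auxiliary curve}

Let $\mu$ be an indeterminate. Choose $\beta, \gamma, \nu$ in an algebraic closure of $\Fp(\mu)$ such that
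\begin{equation}\label{eq: relations}
\beta^2 = 1 + \mu^{p-1}, \qquad \gamma^{p-1} = -\beta^2\mu^{p-1}, \qquad \frac{\nu^p}{\beta^2} + \mu^{p-1}(\nu - \mu^2) = 0.
\end{equation}
The field $R := \Fp(\mu,\beta,\gamma,\nu)$ is a separable extension of $\Fp(\mu)$ of degree at most $2p(p-1)$. Let $k_0$ be its constant field, let $Y/k_0$ be the curve with function field $R$, and put
\[
s := \frac{\beta^2}{\gamma^p}.
\]

\begin{lemma}\label{lem: degree}
We have $[k_0:\Fp]\deg s = [R:\Fp(s)] \leq 2p(p^2-1)$.
\end{lemma}

\begin{proof}
By \eqref{eq: relations}, $s^{-(p-1)} = -\mu^{p(p-1)}(1+\mu^{p-1})$. This is a polynomial of degree $p^2-1$ in $\mu$. So $[R:\Fp(s^{p-1})] \leq 2p(p-1)(p^2-1)$, and it remains to divide by $[\Fp(s):\Fp(s^{p-1})] = p-1$.
\end{proof}

\subsection{A new morphism to $H_t$}

The construction below rests on the substitution $x = u^2$, which turns $2x^{(p+1)/2} + x$ into the product of $u$ and an additive polynomial in $u$. The same substitution underlies the link between these polynomials and the supersingular Artin--Schreier curves studied by van der Geer and van der Vlugt \cite{GV}. We will only need a direct computation.

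\begin{proposition}\label{prop: new Ht}
Suppose that $k_0 \subset K$. Let $t \in K$ be non-constant and put $\theta = t^{p-1}$. There is a new morphism $Y_\theta \to H_t$ defined over $F$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem: admissible}(ii), $t$ is admissible, and $Y_\theta$ is the cover $w^p - w = ts$ of $Y$. Put $U := \gamma w + \nu$. Using \eqref{eq: relations}, we find
\begin{equation}\label{eq: t of U}
\frac{U^p}{\beta^2} + \mu^{p-1}(U - \mu^2) = \frac{\gamma^p}{\beta^2}(w^p - w) = t.
\end{equation}
Let $v$ be a square root of $U$, and define
\[
u := v - \mu, \qquad x(v) := u^2, \qquad y(v) := \frac{v^p}{\beta} + \beta u.
\]
Since $t$ and $\mu$ are algebraically independent over $\Fp$, equation \eqref{eq: t of U} shows that $v$ is transcendental over $\Fp(\mu)$. In particular $v \neq 0$ and $y(v) \neq 0$. From $u^p = v^p - \mu^p$ and $\beta^2 - 1 = \mu^{p-1}$, we get
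\begin{align*}
y(v)^2 - 2u^{p+1} - u^2 &= \frac{v^{2p}}{\beta^2} + 2uv^p + \mu^{p-1}u^2 - 2u(v^p - \mu^p)\\
&= \frac{v^{2p}}{\beta^2} + \mu^{p-1}(v^2 - \mu^2) = t.
\end{align*}
Thus $Q(v) := (x(v),y(v))$ is a point of $H_t$ over $F(Y_\theta)(v)$, and so is $Q(-v)$. Their sum is rational over $F(Y_\theta)$. It therefore defines a morphism
\[
\phi := Q(v) + Q(-v) : Y_\theta \longrightarrow H_t
\]
over $F$.

To see that $\phi$ is new, we compute the pull-back of the invariant differential $\omega = \dd x/y$. Differentials are taken relative to $F$, so $\dd t = 0$. Also $\dd\mu \neq 0$, because $F(Y_\theta)(v)$ is separable over $F(\mu)$. We have $\dd(\beta^2) = -\mu^{p-2}\dd\mu$. Differentiating \eqref{eq: t of U} and dividing by $\mu^{p-2}$ gives
\[
2\mu v\,\dd v = \Bigl(v^2 + \mu^2 - \frac{v^{2p}}{\beta^4}\Bigr)\dd\mu.
\]
As $\dd u = \dd v - \dd\mu$, this becomes
\[
2\mu v\,\dd u = \Bigl(u^2 - \frac{v^{2p}}{\beta^4}\Bigr)\dd\mu = \Bigl(u - \frac{v^p}{\beta^2}\Bigr)\frac{y(v)}{\beta}\,\dd\mu.
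\]
Consequently
\[
Q(v)^*\omega = \frac{2u\,\dd u}{y(v)} = \frac{g(v)}{v}\cdot\frac{\dd\mu}{\beta\mu}, \qquad \text{where } g(v) := (v-\mu)^2 - \frac{v^p(v-\mu)}{\beta^2}.
\]
The same formula holds with $-v$ in place of $v$. Since $g(v) - g(-v) = -4\mu v + 2\mu v^p/\beta^2$, adding the two expressions yields
\[
\phi^*\omega = 2\Bigl(\frac{U^{(p-1)/2}}{\beta^2} - 2\Bigr)\frac{\dd\mu}{\beta}.
\]
The automorphism $\tau$ fixes $\mu$ and $\beta$, and sends $U$ to $U + \gamma$. The difference $(U+\gamma)^{(p-1)/2} - U^{(p-1)/2}$ is a non-zero polynomial in $U$ of degree $(p-3)/2$. It does not vanish, because $U$ has degree $p$ over $\Fbar(Y)$. Hence $\tau^*\phi^*\omega \neq \phi^*\omega$, and $\phi$ is new.
\end{proof}

\subsection{Unbounded ranks over extensions of bounded degree}

\begin{theorem}\label{thm: five seven}
Let $E$ be a non-isotrivial elliptic curve over a global function field $K$ of characteristic $p \in \{5,7\}$. For every $r \geq 1$ there is a separable extension $L/K$ such that
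\[
[L:K] \leq 2p(p-1)(p^2-1) \qquad \text{and} \qquad \rk E(L) \geq r.
\]
\end{theorem}

\begin{proof}
By \eqref{eq: jHt}, there is a non-constant $t$, separable of degree at most $(p-1)/2$ over $K$, with $j(H_t) = j(E)$. Since $j(E) \neq 0, 1728$, the curves $E$ and $H_t$ become isomorphic over an extension of $K(t)$ of degree at most $2$. Adjoining $k_0$, we obtain a separable extension $K'/K$ with
\[
[K':K] \leq (p-1)[k_0:\Fp], \qquad k_0(t) \subset K', \qquad E \times_K K' \simeq H_t.
\]

We apply Proposition~\ref{prop: construction} over the perfect closure of $K'$, to the distinct elements $\theta_i := t^{(p-1)p^i}$ with $1 \leq i \leq r$. The space $V$ is spanned by $t^p, \ldots, t^{p^r}$. Its non-zero elements are transcendental over $\Fp$, so they are admissible by Lemma~\ref{lem: admissible}(ii). Proposition~\ref{prop: new Ht} gives new morphisms $Y_{\theta_i} \to H_{t^{p^i}}$. The target is the $p^i$-power Frobenius twist of $H_t$, and composing with the iterated Verschiebung gives new morphisms $Y_{\theta_i} \to H_t$.

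We thus obtain a curve with a function of degree $\deg s$ and with $r$ independent morphisms to $E$. By Proposition~\ref{prop: specialisation}, there is a separable extension $L/K'$ of degree at most $\deg s$ with $\rk E(L) \geq r$. Lemma~\ref{lem: degree} gives
\[
[L:K] \leq (p-1)[k_0:\Fp]\deg s \leq 2p(p-1)(p^2-1). \qedhere
\]
\end{proof}

This bound equals $960$ for $p = 5$ and $4032$ for $p = 7$. Combining Theorems~\ref{thm: main}, \ref{thm: five seven} and~\ref{thm: Jacobians}, we conclude:

\begin{corollary}
Let $K$ be a global function field of characteristic $p$. If $p \leq 7$, no non-isotrivial elliptic curve over $K$ satisfies Honda's bound \eqref{eq: Honda}. For every $p$, the bound fails for some abelian variety over $K$ without isotrivial isogeny factor.
\end{corollary}

\begin{remark}
Sections~\ref{sect: families} and~\ref{sect: specialisation} apply in every characteristic. The restrictions on $p$ come only from the available families: $B_\theta$ has genus one exactly when $p \leq 3$, and $H_t$ exactly when $p \in \{5,7\}$. For $p \geq 11$, we do not know a pair $(Y,s)$ over a finite field for which some $Y_\theta$ has a new morphism to a non-isotrivial elliptic curve.
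\end{remark}

\end{document}
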